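\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ran}{\mathbb{R}_{\mathrm{an}}}
\newcommand{\Rae}{\mathbb{R}_{\mathrm{an},\exp}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{LINEARIZATION AND GROWTH OF O-MINIMAL GERMS}
\author{Claude}
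\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an o-minimal expansion of the real field all of whose o-minimal expansions are exponentially bounded and define no non-integer iterate of the exponential. The obstruction is parametric resonance in a Hill equation. We also prove that a countable group of analytic germs is conjugate to a group of o-minimal germs if and only if its nontrivial elements have no accumulating fixed points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a real germ with an isolated fixed point, which we send to $+\infty$ by the logarithmic chart $x=-\log z$. To \emph{linearize} $f$ is to solve \emph{Abel's equation} $\varphi\circ f=\varphi+1$. A solution embeds $f$ in the flow $\varphi^{-1}(\varphi+t)$ of its fractional iterates. Smooth solutions always exist, and the real problem is to find one which is as tame as $f$. Koenigs did so for analytic germs at a hyperbolic fixed point \cite{Koe}. For $f=\exp$, Kneser found an analytic solution \cite{Kne}, and Szekeres looked for a distinguished one \cite{Sze}.

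Peran, Resman, Rolin and Servi solved the problem for hyperbolic \emph{Dulac germs}, which arise as return maps of polycycles: the linearizing coordinate is again a Dulac germ \cite{PRRS}. For a parabolic Dulac germ it lies in a larger class \cite{MRRZ}. This raises a general question. Can a tame class of germs always be enlarged, without losing tameness, until it contains its linearizing coordinates?

The usual meaning of ``tame'' in this subject is \emph{definable in an o-minimal expansion of the real field}. It implies that fixed points do not accumulate, which is the conclusion sought in Dulac's problem. It was established for the transition maps of non-resonant saddles by Kaiser, Rolin and Speissegger \cite{KRS}. For first order differential equations the analogous question has a positive answer, given by Speissegger's \emph{Pfaffian closure} \cite{Spe}.

For Abel's equation the question is tied to growth, because the inverse of a linearizing coordinate of $\exp$ outgrows every iterate of $\exp$. The Pfaffian closure of a polynomially bounded structure is exponentially bounded \cite{LMS}, and van den Dries and Miller asked whether all o-minimal structures are \cite{DM}. Marker and Miller proposed an Abel function of $\exp$ as a test case \cite{MM}. Padgett built from it a Hardy field closed under composition \cite{Pad}, and Fu reduced its o-minimality to a regularity assumption \cite{Fu}. Among Hardy fields, enlargement is always possible: no maximal Hardy field is exponentially bounded \cite{Bos}. Two o-minimal structures need not have a common o-minimal expansion \cite{RSW}, but this leaves open whether each one can be enlarged separately.

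Our main result (Theorem B, Section~\ref{sec:main}) shows that it cannot. We consider the analytic solutions of the linear functional equation
\begin{equation}\label{eq:Q}
Q(x)=e^{2x}\,Q(e^x)-\tfrac14 .
\end{equation}
They correspond to Hill equations on the circle of orbits of $\exp$. Every solution generates an o-minimal structure. This structure has an o-minimal expansion which is not exponentially bounded if and only if the Hill equation is free of parametric resonance. Hence \emph{some maximal o-minimal structures are exponentially bounded}, and there is no analogue of the Pfaffian closure for Abel's equation. The failure also occurs for a hyperbolic germ (Proposition~\ref{prop:hyp}), so the Dulac hypothesis of \cite{PRRS} cannot be traded for o-minimality.

Our second result (Theorem C) goes in the opposite direction. If the nontrivial elements of a countable group of analytic germs have no accumulating fixed points, then a single analytic change of coordinate makes the whole group o-minimal. Up to conjugacy, the non-accumulation property of Dulac's problem is therefore \emph{equivalent} to o-minimality.

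Both results come from a criterion for o-minimality (Theorem A, Section~\ref{sec:omin}). It says that very slowly growing germs can be used as charts at infinity, and that \emph{different charts may be used at different infinitely large points}. The charts need not be compatible with one another, so they can carry global invariants, such as a monodromy, which no local computation detects. When there is only one chart, the criterion covers the test case of \cite{MM}. We use that case only for the last part of Theorem B.

The proof of Theorem A combines several known ideas. These are Boshernitzan's iterated logarithmic derivatives \cite{Bos,Pad}, Wilkie's counting of valuations \cite{Wil96}, derivations as a test for nonsingular solutions \cite{JW}, divided differences at colliding points \cite{GY}, and the theorems of Lion \cite{Lio} and Wilkie \cite{Wil99}.

We do not decide whether \emph{some} o-minimal structure contains a linearizing coordinate for each of its germs.

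\section{Notation and main results}\label{sec:main}

\subsection{Definitions and notation}

Unless stated otherwise, germs are taken at $+\infty$, and inequalities between germs hold for large $x$. We denote by $\D$ the group of $\mathcal C^\infty$ germs $f$ with $f'>0$ and $f\to+\infty$, and by $\D^\omega$ the subgroup of those which are analytic on a half-line. The iterates of $\exp$ and $\log$ are written $\exp_n$ and $\log_n$. An \emph{Abel function of $\exp$} is a germ $A\in\D$ with $A\circ\exp=A+1$.

\emph{Definable} means definable with real parameters. An expansion of the real field is \emph{o-minimal} if its definable subsets of $\R$ are finite unions of points and intervals. Its definable germs are then eventually monotone and eventually $\mathcal C^k$ for each $k$, and the derivatives of a bounded definable germ tend to $0$. It is \emph{exponentially bounded} if each definable germ is bounded by some $\exp_n$.

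We write $\Ran$ for the real field with restricted analytic functions. If $\mathcal F$ is a family of analytic germs, $\Rae(\mathcal F)$ is the expansion of $\Ran$ by $\exp$ and by the restriction of each $f\in\mathcal F$ to a half-line $[c_f,+\infty)$ near which $f$ is analytic. The definable sets do not depend on the choice of $c_f$.

We use the following published results.

\begin{enumerate}
\item[(F1)] \cite{Spe} Every o-minimal expansion of the real field has an o-minimal expansion, its Pfaffian closure, which defines $\exp$ and the antiderivatives of its own continuous definable functions on intervals.
\item[(F2)] \cite[Theorem 1.9]{Wil99} Consider an expansion of the real ordered field by $\mathcal C^\infty$ functions $\R^n\to\R$. Suppose that, for each quantifier-free definable set, the number of connected components of its intersections with affine subspaces is bounded. Then the expansion is o-minimal.
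\item[(F3)] \cite{Wil96}, \cite[Section 5]{vdD} If an elementary extension of $\Ran$ is the definable closure of $\R$ and $n$ further elements, then the value group of its natural valuation has dimension at most $n$ over $\Q$.
\item[(F4)] \cite[Lemma 6]{Whi} For every $\mathcal C^\infty$ germ $u$ and every positive continuous germ $\varepsilon$, there is an analytic germ $w$ such that $w^{(k)}-u^{(k)}=O(\varepsilon)$ for all $k\ge0$.
\end{enumerate}

Put $Ng=g''/g'$, and let $Sg=(Ng)'-\frac12(Ng)^2$ be the Schwarzian derivative. The \emph{pull-back} of a potential $P$ by a $\mathcal C^3$ map $g$ with $g'>0$ is
\[
g^*P=(P\circ g)\,g'^2+\tfrac12Sg .
\]
We have $(g\circ h)^*P=h^*g^*P$. The map $y\mapsto(y\circ g)\,g'^{-1/2}$ sends the solutions of $y''+Py=0$ onto those of $y''+(g^*P)y=0$. If $w'=z^{-2}$, then $\frac12Sw=-z''/z$, so that
\begin{equation}\label{eq:liouville}
P=w^*\widetilde P,\qquad\text{where }\ \widetilde P\circ w=z^3(z''+Pz).
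\end{equation}

We fix once and for all an Abel function $A\in\D^\omega$ of $\exp$, for instance Kneser's. Equation \eqref{eq:Q} reads $\exp^*Q=Q$. Its analytic solutions are therefore the germs $Q=A^*q$, where $q$ is analytic and $1$-periodic.

\begin{defn}
An analytic $1$-periodic function $q$ is \emph{resonant} if the Hill equation $y''+qy=0$ has a solution which is unbounded on $\R$ and has infinitely many zeros.
\end{defn}

\begin{example}\label{ex:q}
Let $q(t)=\pi^2-2\pi\sin2\pi t-\sin^4\pi t$. The function
\[
y(t)=\sin(\pi t)\exp\Big(\int_0^t\sin^2\pi s\,ds\Big)
\]
solves the Hill equation. It vanishes exactly on $\Z$, and $y(t+1)=-e^{1/2}y(t)$. Hence $q$ is resonant.
\end{example}

\subsection{The main results: Theorems B and C}

\begin{thmB}[Resonance and growth]
Let $q$ be analytic and $1$-periodic, and let $Q=A^*q$.
\begin{enumerate}
\item The structure $\Rae(Q)$ is o-minimal.
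\item If $q$ is resonant, then every o-minimal expansion of the real field which defines the germ $Q$ is exponentially bounded.
\item If $q$ is not resonant, then some o-minimal expansion of $\Rae(Q)$ defines an analytic Abel function of $\exp$, and so is not exponentially bounded.
\end{enumerate}
\end{thmB}

\begin{cor}\label{cor:B}
Let $q$ be as in Example~\ref{ex:q}, and let $\mathcal S$ be any o-minimal expansion of the o-minimal structure $\Rae(Q)$. Then:
\begin{enumerate}
\item $\mathcal S$ is exponentially bounded;
\item the only definable germs which tend to $+\infty$ and commute with $\exp$ are the integer iterates of $\exp$;
\item no germ solving $z''+Qz=z^{-3}$ is definable in $\mathcal S$.
\end{enumerate}
\end{cor}

By Zorn's lemma, $\mathcal S$ can be taken maximal among o-minimal structures. Part (3) contrasts with the situation for Hardy fields: every Hardy field containing $Q$ extends to one containing a solution of this equation \cite{ADH}.

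\begin{thmC}[Non-accumulation and o-minimality]
For a countable subgroup $G$ of $\D^\omega$, the following are equivalent:
\begin{enumerate}
\item no element of $G\setminus\{\id\}$ has arbitrarily large fixed points;
\item there exists $L\in\D^\omega$ such that $\Rae(L^{-1}GL)$ is o-minimal.
\end{enumerate}
\end{thmC}

\begin{rem}
The conjugacy $L$ is in general not definable. For example, let $h$ lift one of Arnold's analytic circle diffeomorphisms which have an irrational rotation number and are not $\mathcal C^1$-conjugate to a rotation \cite{Arn}. The group generated by $x+1$ and $h$ satisfies (1). We obtain two commuting germs, definable in one o-minimal structure, which no $\mathcal C^1$ change of coordinate turns into translations.
\end{rem}

\begin{prop}[A hyperbolic germ]\label{prop:hyp}
There exists $f\in\D^\omega$ with $f(x)=x+1+O(x^{-3/2})$ such that $\Rae(f)$ is o-minimal, but no solution of $\varphi\circ f=\varphi+1$ is definable in an o-minimal expansion of $\Ran$.
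\end{prop}

Theorem B and its corollary are proved in Section~\ref{sec:B}. Theorem C and Proposition~\ref{prop:hyp} are proved in Section~\ref{sec:C}.

\section{Slow germs}\label{sec:slow}

This section describes the germs which will serve as charts. They all have the same asymptotic behavior in the scale of iterated logarithms, a phenomenon stressed by \'Ecalle \cite{Eca}.

\subsection{Regular and slow germs}

Let $\mathcal I$ be the set of smooth germs $\varepsilon$ such that $\varepsilon^{(k)}=O(x^{-k-1})$ for all $k\geq 0$.

\begin{defn}
A germ $f\in\D$ is \emph{regular} if $f^{(k+1)}=O(x^{-k}f')$ for all $k$, or equivalently if $Nf\in\mathcal I$. It is \emph{slow} if $f\circ\exp_n$ is regular for all $n\ge0$.
\end{defn}

Let $u=f\circ\exp$. For $1\le k\le m$, the germs $x^kf^{(k)}(x)$ and the germs $u^{(k)}(\log x)$ span the same space over $\R$. Hence
\begin{equation}\label{eq:crit}
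f\text{ is regular}\iff u^{(k+1)}=O(u')\ \text{for all }k\iff (Nu)^{(k)}=O(1)\ \text{for all }k .
\end{equation}
If $g$ is regular and $f\in\D$ is arbitrary, Fa\`a di Bruno's formula gives
\begin{equation}\label{eq:faa}
\frac{x^k(f\circ g)^{(k+1)}}{(f\circ g)'}=O\Big(\sum_{j=0}^k\Big|\frac{f^{(j+1)}}{f'}\circ g\Big|\,(xg')^j\Big).
\end{equation}

\begin{lem}\label{lem:reg}
Let $f,g$ be regular and let $F$ be slow.
\begin{enumerate}
\item We have $xf'=O(f)$ and $\log f'=O(\log x)$. Each derivative of $f^{-1}$ is bounded by a power of $f^{-1}$.
\item The germ $f\circ g$ is regular. The germs $f\circ F$ and $F\circ\exp$ are slow.
\item We have $F=o(\log_nx)$ for all $n$, and $x^kF^{(k)}=o(1/\log x)$ for all $k\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $Nf=O(1/x)$, we have $\log f'=O(\log x)$, and $f'$ varies by a bounded factor on $[x/2,x]$. Thus $f(x)\ge f(x)-f(x/2)\ge cxf'(x)$ for some $c>0$. The derivatives of $f^{-1}$ are polynomials in $1/f',f'',f''',\dots$ evaluated at $f^{-1}$, and these germs are polynomially bounded.

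(2) The first claim follows from \eqref{eq:faa} and $xg'=O(g)$. The others follow from it and from the definition.

(3) Each $F\circ\exp_{n+1}$ is polynomially bounded, which gives the first claim. The germ $F_2=F\circ\exp_2$ is slow, so $F_2'=O(F_2/x)\to0$. Now $x\log x\,F'(x)=F_2'(\log_2x)$, and the case $k>1$ follows by regularity.
\end{proof}

\subsection{Examples: towers and their limits}

\begin{lem}\label{lem:abel}
Let $g$ be $\log$ or a slow germ. The equation $F\circ g=F-1$ has solutions in $\D$, and all of them are slow.
\end{lem}

\begin{proof}
The space of orbits of $g$ near $+\infty$ is a circle. An orientation preserving diffeomorphism onto $\R/\Z$ lifts to a solution.

Let $F$ be any solution. Put $u=N(F\circ\exp)$ and $h=\log\circ g\circ\exp$. Then $h$ is $\log$ or slow, so $h'\to0$, and all derivatives of $h'$ and of $Nh$ are bounded. The equation gives $u=(u\circ h)h'+Nh$. If $u,\dots,u^{(k-1)}$ are bounded, differentiating $k$ times gives
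\[
|u^{(k)}(x)|\le\tfrac12|u^{(k)}(h(x))|+C\qquad\text{for }x\ge x_0,
\]
with $x_0$ large. The $h$-orbit of every $x\geq x_0$ reaches the compact interval $[h(x_0),x_0]$, so $u^{(k)}$ is bounded. By \eqref{eq:crit}, $F$ is regular. If $g$ is slow, then so is $F=F\circ g+1$. If $g=\log$, then $F\circ\exp_n=F+n$ is regular for all $n$.
\end{proof}

\begin{defn}
A \emph{tower} is a sequence $(L_n)_{n\ge0}$ in $\D$ with $L_0=\log$ and $L_{n+1}\circ L_n=L_{n+1}-1$. A \emph{limit} of the tower is a germ $L\in\D$ such that $L\circ L_n^{-1}$ is regular for all $n$.
\end{defn}

By Lemma~\ref{lem:abel}, towers exist and $L_n$ is slow for $n\ge1$. Their formal counterparts are the hyperlogarithms of \cite{DHK}. Since $L_{n+1}\circ L_n^{-1}=L_{n+1}+1$, the germ $L_m\circ L_n^{-1}$ is slow whenever $m>n$.

\begin{lem}[Limits]\label{lem:limit}
Fix a tower.
\begin{enumerate}
\item If $L$ is a limit, then $L$ and all the germs $L\circ L_n^{-1}$ are slow.
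\item If $L$ is a limit and $\varepsilon^{(k)}=O(e^{-x})$ for all $k\ge1$, then $L+\varepsilon$ is a limit.
\item For every germ $\psi\to+\infty$, there is an analytic limit $L\le\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $L\circ L_n^{-1}=(L\circ L_{n+1}^{-1})\circ(L_{n+1}+1)$ and $L=(L\circ L_1^{-1})\circ L_1$, and apply Lemma~\ref{lem:reg}(2).

(2) Suppose that $H\in\D$ has a regular inverse and that $H(s)\ge e^s$. By Lemma~\ref{lem:reg}(1),
\begin{equation}\label{eq:flat}
(\varepsilon\circ H)^{(k)}=O(e^{-H/2})=O(e^{-s})\qquad\text{for all }k\ge1 .
\end{equation}
This applies to $H=L_n^{-1}\circ\exp$. As $L\circ H$ is slow, $(L\circ H)'\ge s^{-C}$ for some $C$. So $(L+\varepsilon)\circ H$ has a positive derivative and satisfies the condition in \eqref{eq:crit}.

(3) Represent each $L_m$ by an increasing diffeomorphism of $\R$. Let $\sigma(s)=1/(1+e^{-s})$. Each $\sigma^{(k)}/\sigma'$, $k\geq1$, is bounded on $\R$. For constants $b_m$ to be chosen, put
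\[
\Lambda=\sum_{m\ge1}\sigma(L_m-b_m),\qquad H_{m,n}=L_m\circ L_n^{-1}\circ\exp,\qquad u_{m,n}=\sigma(H_{m,n}-b_m).
\]
For $n<m$ the germ $H_{m,n}$ is slow. So there is $s_m\ge m$ such that $|H_{m,n}^{(k+1)}|\le H_{m,n}'\le1$ on $[s_m,+\infty)$, for all $n<m$ and $k\le m$. On that half-line $|u_{m,n}^{(k+1)}|\le C_ku_{m,n}'$, where $C_k$ depends only on $k$. Choose $b_m$ so large that:
\begin{enumerate}
\item[(a)] $|u_{m,n}^{(k)}(s)|\le2^{-m}e^{-s}$ on $[0,s_m]$, for $n<m$ and $0\le k\le m+1$;
\item[(b)] $\sigma(L_m-b_m)\le2^{-m}$ wherever $\psi\le m+3$.
\end{enumerate}
By (a), the series converges locally uniformly with all its derivatives on a half-line. Each term increases to $1$, so $\Lambda\in\D$. By (b), $\Lambda\le\psi-2$.

Fix $n$ and $k$, and let $u=\Lambda\circ L_n^{-1}\circ\exp=\sum_mu_{m,n}$. For $m>\max(n,k)$ and $s\geq 0$ we have
\[
|u_{m,n}^{(k+1)}|\le C_ku_{m,n}'+2^{-m}e^{-s}.
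\]
Each of the finitely many other terms satisfies $u_{m,n}^{(k+1)}=O(u_{m,n}'+e^{-s})$. For $m>n$ this holds because $H_{m,n}$ is slow, and for $m\le n$ it follows from \eqref{eq:flat}. Finally $u'\ge u_{n+1,n}'\ge e^{-s}$ for large $s$, again because $H_{n+1,n}$ is slow. Hence $u^{(k+1)}=O(u')$, and $\Lambda$ is a limit. By (F4) and (2), there is an analytic limit $L$ with $L-\Lambda\to0$.
\end{proof}

\subsection{Logarithmic derivatives}

The derivatives of a slow germ determine rationally the orders of magnitude of the iterated logarithms. The sequence $(u_j)$ in the next proof is due to Boshernitzan \cite{Bos}, see also \cite[Section 2]{Pad}.

\begin{lem}\label{lem:logder}
Let $F$ be slow and $j\ge1$. There is a rational function $R_j$ such that, for each $C>0$,
\[
\log R_j(\beta_1,\dots,\beta_j)\sim\log_{j+1}x\qquad(x\to+\infty),
\]
uniformly for $|\beta_k-x^kF^{(k)}(x)|\le Cx^{-1/2}$, $1\le k\le j$.
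\end{lem}

\begin{proof}
Let $\delta=(1/F')\,d/dx$, $y_j=\log_jx$ and $F_j=F\circ\exp_j$. Put $u_1=\delta y_1$ and $u_{j+1}=\delta u_j/u_j$. Since $\delta y_j=y_j\,\delta y_{j+1}$ and $\delta y_{j+1}=1/F_{j+1}'(y_{j+1})$, we have
\begin{equation}\label{eq:dy}
\log\delta y_j=y_{j+1}-\log F_{j+1}'(y_{j+1})\sim y_{j+1}.
\end{equation}
We claim that $u_j=(1+\varepsilon_j(y_j))\,\delta y_j$ with $\varepsilon_j\in\mathcal I$. This holds for $j=1$ with $\varepsilon_1=0$. If it holds for $j$, we differentiate $\log u_j$ with respect to $y=y_{j+1}$. By \eqref{eq:dy}, the claim then holds for $j+1$ with
\[
\varepsilon_{j+1}(y)=-NF_{j+1}(y)+\frac{e^y\varepsilon_j'(e^y)}{1+\varepsilon_j(e^y)}\in\mathcal I .
\]
Consequently $\log u_j\sim\log_{j+1}x$.

Let $b_k=x^kF^{(k)}$ and $\theta=x\,d/dx$, so that $\theta b_k=kb_k+b_{k+1}$ and $\delta=\theta/b_1$. Then $u_j=U_j/W_j$, where $U_j,W_j$ are the polynomials in $b_1,\dots,b_j$ defined by
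\[
U_1=1,\quad W_1=b_1,\quad U_{j+1}=W_j\,\theta U_j-U_j\,\theta W_j,\quad W_{j+1}=b_1U_jW_j .
\]
By induction, using $U_j=u_jW_j$, both $\log U_j$ and $\log W_j$ are $O(\log_2x)$. The $b_k$ are bounded, so replacing them by the $\beta_k$ changes $U_j$ and $W_j$ by $O(x^{-1/2})$. This changes $u_j$ by a factor $1+o(1)$. We take $R_j=U_j/W_j$.
\end{proof}

\section{O-minimality}\label{sec:omin}

We show that certain systems of equations have finitely many nonsingular solutions. An infinite sequence of solutions would give a non-real solution in an ultrapower. The field which it generates would then have too many independent valuations for its number of generators.

\subsection{A rank inequality}

Fix a nonprincipal ultrapower $\R^*$ of $\R$ over $\mathbb N$. Real sets and functions extend to $\R^*$. In particular, germs can be evaluated on the set $\Omega$ of positive infinite elements. In $\R^*$, the notation $b=O(a)$ means that $|b|\le C|a|$ for a real $C$. For $a,b\in\Omega$ we write
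\[
a\approx_1b\quad\text{if }\ \log_pa-\log_qb\ \text{ is finite for some }p,q\in\mathbb N .
\]
This is an equivalence relation.

Let $v$ be the valuation whose ring consists of the finite elements. For $a\in\Omega$, the \emph{class} $[a]$ is the archimedean class of $v(a)$. Thus $[a]=[b]$ if and only if $\log_2a-\log_2b$ is finite. We write $[a]<[b]$ if $\log a/\log b$ is infinitesimal. For a $\Q$-subspace $V$ of the value group, $[V]$ is the set of classes of its nonzero elements. A nontrivial combination of elements of distinct classes belongs to one of these classes. Hence
\begin{equation}\label{eq:dim}
\dim W\ge\dim V+\#\big([W]\setminus[V]\big)\qquad\text{for }V\subseteq W .
\end{equation}

In this section, a \emph{field} is the $\Ran$-definable closure $K$ of $\R$ and finitely many elements of $\R^*$. The least number of such elements is its \emph{rank} $\rk K$. By (F3), $\dim v(K^\times)\le\rk K$.

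\begin{defn}
A \emph{logarithmic pair} $(K,V)$ consists of a field $K$ and a subspace $V\subseteq v(K^\times)$ such that $\log z\in K$ for all positive $z\in K$ with $v(z)\in V$. We put $\Delta(K,V)=\rk K-\dim V$.
\end{defn}

The logarithm of a positive element of valuation $0$ is $\Ran$-definable from that element. So it is enough to check the condition for elements whose valuations span $V$.

\begin{lem}\label{lem:step}
Let $(K,V)$ be a logarithmic pair and $y\in\Omega$. Suppose that $K$ contains an element $\tilde y=y+O(y^{1/2})$. Then there is a logarithmic pair $(K',V')$ containing $(K,V)$ such that:
\begin{enumerate}
\item $\Delta(K',V')\le\Delta(K,V)$;
\item $K'$ contains an element $\log y+O((\log y)^{1/2})$;
\item every class in $[V']\setminus[V]$ is of the form $[w]$, with $\log_3w-\log_3y$ finite.
\end{enumerate}
\end{lem}

\begin{proof}
If some positive $z\in K$ with $v(z)\in V$ satisfies $|\log(\tilde y/z)|\le(\log y)^{1/2}$, we keep $(K,V)$ and use $\log z$ for (2).

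Otherwise $v(\tilde y)\notin V$. Adjoin $\log\tilde y$ to $K$ and $v(\tilde y)$ to $V$. Then (1) and (2) hold. An element of $V'\setminus V$ is a rational multiple of $v(w)$, where $w=(\tilde y/z)^{\pm1}$, $v(z)\in V$ and $\log w>(\log y)^{1/2}$. If $\log w/\log y$ is infinite, then $[w]$ is the class of $v(z)$, which lies in $[V]$. If not, then $\frac12\log_2y\le\log_2w\le\log_2y+O(1)$, which gives (3).
\end{proof}

\begin{prop}[Rank inequality]\label{prop:rank}
Let $(K,V)$ be a logarithmic pair with $K\ne\R$. Let $F_1,\dots,F_s$ be slow germs, $s\ge0$, and let $a_1,\dots,a_s\in\Omega$ be pairwise inequivalent for $\approx_1$. Suppose that, for each $i$, the field $K$ contains $a_i$, $F_i(a_i)$, and elements
\[
c_{i,k}=F_i^{(k)}(a_i)+O(a_i^{-k-1}),\qquad1\le k\le d_i .
\]
Then $\Delta(K,V)>\sum_{i=1}^s(d_i+1)$.
\end{prop}

\begin{proof}
The set $[V]$ is finite. Choose $n$ such that $[\log_ja_i]\notin[V]$ for all $i$ and all $j\ge n$. Apply Lemma~\ref{lem:step} successively to $y=\log_ma_i$, for $m=0,\dots,n-1$ and for each $i$. We obtain a pair $(K',V')$ with $\Delta(K',V')\le\Delta(K,V)$.

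\emph{The classes $[\log_ja_i]$, $j\ge n$, are distinct and lie outside $[V']$.} They are distinct because the $a_i$ are inequivalent. If one of them lay in $[V']$, then $\log_{j+3}a_i-\log_{m+3}a_{i'}$ would be finite for some $i'$ and some $m<n$. This forces $i=i'$ and $j=m$, a contradiction.

\emph{The classes $[\log_ja_i]$, $n\le j\le n+d_i$, occur in $K'$.} Drop the index $i$, and put $y_m=\log_ma$ and $\Phi_m=F\circ\exp_m$. For $m\le n$, the field $K'$ contains an element $\tilde y_m=y_m+O(y_m^{1/2})$. We claim that it also contains elements
\[
\beta_{m,k}=y_m^k\,\Phi_m^{(k)}(y_m)+O(y_m^{-1/2}),\qquad1\le k\le d .
\]
For $m=0$, take $a^kc_k$. Next, $\Phi_{m+1}^{(k)}(y_{m+1})$ is an integer combination of the $y_m^l\Phi_m^{(l)}(y_m)$, $1\le l\le k$. Form the same combination of the $\beta_{m,l}$ and multiply it by $\tilde y_{m+1}^k$. By Lemma~\ref{lem:reg}(3), the error is $O(y_{m+1}^ky_m^{-1/2})+O(y_{m+1}^{-1/2})=O(y_{m+1}^{-1/2})$. This proves the claim. Now $\tilde y_n$ has class $[y_n]$. By Lemma~\ref{lem:logder} applied to $\Phi_n$, the element $R_l(\beta_{n,1},\dots,\beta_{n,l})$ has class $[y_{n+l}]$ for $1\le l\le d$.

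\emph{There is one more class.} Since $K'\neq\R$, it contains positive infinite elements. Let $w$ be one of least class. Then $[w]\notin[V']$, for otherwise $K'$ would contain a logarithm of smaller class. Moreover $[w]\le[F_i(a_i)]<[\log_ja_i]$ for all $i$ and $j$.

By (F3) and \eqref{eq:dim}, $\rk K'\ge\dim V'+\sum_i(d_i+1)+1$.
\end{proof}

\subsection{Atlases and derivations}

Let $(L_n)$ be a tower. For $n\ge1$ and $a,b\in\Omega$, we write
\[
a\approx_nb\quad\text{if }\ L_{n-1}^{\circ p}(a)-L_{n-1}^{\circ q}(b)\ \text{ is finite for some }p,q\in\mathbb N .
\]
For $n=1$ this is the previous relation. Each $L_n$ has a bounded derivative, so these are equivalence relations, and
\begin{equation}\label{eq:equiv}
a\approx_nb\ \Longrightarrow\ L_n(a)-L_n(b)\text{ is finite}\ \Longrightarrow\ a\approx_{n+1}b .
\end{equation}
Their increasing union is denoted by $\approx_\infty$. Note that $L_n(a)\approx_{n+1}a$.

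\begin{defn}[Atlas]
An \emph{atlas} assigns a germ $\Lambda_a\in\D$ to each $a\in\Omega$, in one of the following two ways:
\begin{enumerate}
\item[(I)] each $\Lambda_a$ is an Abel function of $\exp$, and $\Lambda_a=\Lambda_b$ whenever $a\approx_1b$;
\item[(II)] each $\Lambda_a$ is a limit of one fixed tower, and $\Lambda_a=\Lambda_b$ whenever $a\approx_\infty b$.
\end{enumerate}
\end{defn}

The germs $\Lambda_a$ are not required to be analytic, and no relation is imposed between the germs attached to inequivalent points.

A \emph{derivation} is a map $D:\R^*\to\R^*$ such that $D(P(z))=\sum_i\partial_iP(z)\,Dz_i$ whenever $P$ is an $\Ran$-definable $\mathcal C^1$ function on an open set $U\subseteq\R^n$ and $z\in U^*$. A derivation can be prescribed arbitrarily on a basis of $\R^*$ over $\R$ for definable closure. Indeed, a tuple of distinct basis elements lies in no definable set with empty interior. So each element of $\R^*$ is the value at such a tuple of a definable function which is $\mathcal C^1$ and uniquely determined near it. In particular, the restrictions of derivations to a field $K$ form an $\R^*$-vector space of dimension $\rk K$.

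Fix $r\ge1$. We say that $D$ \emph{respects} a smooth function $F$ \emph{at} $a$, to order $r$, if
\begin{equation}\label{eq:respect}
D\big(F^{(k)}(a)\big)=F^{(k+1)}(a)\,Da\qquad\text{for }0\le k\le r .
\end{equation}
By the chain rule, if $D$ respects $H\in\D$ at $a$ and $F$ at $H(a)$, then it respects $F\circ H$ at $a$. Likewise, if $D$ respects $H\in\D$ at $a$, then it respects $H^{-1}$ at $H(a)$.

\begin{prop}[Existence of derivations]\label{prop:der}
Fix an atlas, an order $r$, and a finite set $X\subset\R^*$ not contained in $\R$. There is a derivation which does not vanish identically on $X$, and which respects $\log$ and $\Lambda_a$ at every $a\in X\cap\Omega$.
\end{prop}

\begin{proof}
A \emph{configuration} is a finite set $X\not\subseteq\R$, together with a finite set of pairs $(F,a)$, where $F\in\D$ and $a\in X\cap\Omega$. It is \emph{rigid} if every derivation which respects all its pairs vanishes on $X$. Suppose that the configuration in the statement is rigid.

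If $F=\widetilde F\circ H+c$ with $c\in\R$, we may replace $(F,a)$ by the two pairs $(H,a)$ and $(\widetilde F,H(a))$, and add $H(a)$ to $X$. This operation, which we call a \emph{shift}, preserves rigidity by the chain rule.

A set of pairs with slow germs is \emph{separated} if any two of them, $(F,a)$ and $(\widetilde F,b)$, with $a\approx_1b$, have $F=\widetilde F$ and $a-b$ finite. A configuration has \emph{height} $n\ge0$ if its pairs can be divided into \emph{frozen} and \emph{active} ones so that:
\begin{itemize}
\item the frozen pairs have slow germs and form a separated set;
\item the active pairs are of the form $(L_j,a)$ with $j\le n$;
\item if $n\ge1$, no point of a frozen pair is $\approx_n$-equivalent to a point of an active pair.
\end{itemize}
We use shifts to reach height $0$, and then derive a contradiction.

\smallskip
\emph{1. Reaching a finite height in case} (II). By \eqref{eq:equiv}, we can choose $m\ge1$ such that $L_m(a)-L_m(b)$ is finite whenever $a,b\in X\cap\Omega$ and $a\approx_\infty b$. Shift each $(\Lambda_a,a)$ to $(L_m,a)$ and $(\Lambda_a\circ L_m^{-1},L_m(a))$, and freeze the second pair. If $L_m(a)\approx_1L_m(b)$, then $a\approx_\infty b$. So the frozen pairs are separated.

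Suppose that $L_m(a)\approx_mb$, where $b$ is the point of an active pair. Then $a\approx_\infty b$, so both $L_m(a)$ and $L_m(L_m(a))$ are at finite distance from $L_m(b)$. This is absurd. We have reached height $m$.

\smallskip
\emph{2. From height $n\geq1$ to height $n-1$.} Let $g=L_{n-1}$. For the active pairs $(L_n,a)$, choose integers $p_a\ge0$ such that $g^{\circ p_a}(a)-g^{\circ p_b}(b)$ is finite whenever $a\approx_nb$. This property persists if the same integer is added to all the $p_a$. Put $\hat a=g^{\circ p_a}(a)$. Distinct points of a $g$-orbit are infinitely far apart. So we can also arrange that $g(\hat a)-g(c)$ is infinite for every such $a$ and every point $c$ of the present configuration.

Using $L_n=L_n\circ g+1$, shift $(L_n,a)$ repeatedly to the active pairs $(g,g^{\circ i}(a))$, $0\le i<p_a$, and the pair $(L_n,\hat a)$, which we freeze. The new points are $\approx_n$-equivalent to old active points, hence to no old frozen point. If $\hat a\approx_1\hat b$, then $a\approx_nb$, so $\hat a-\hat b$ is finite. The frozen pairs are therefore still separated.

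Let $n\ge2$, and suppose that $\hat a\approx_{n-1}c$ for an active point $c$. Then $g(\hat a)-g(c)$ is finite. So $c$ is a new point $g^{\circ i}(b)$ with $i<p_b$, and $a\approx_nb$. It follows that $g(\hat b)-g(c)$ is finite, which is false. We have reached height $n-1$.

In case (I), we perform only this step, with $n=1$, with no frozen pairs, and with $\Lambda_a$ in place of $L_1$. The result is separated because $\Lambda_a$ depends only on the $\approx_1$-class of $a$.

\smallskip
\emph{3. A configuration of height $0$ is not rigid.} Let $K$ be the field generated by $X$ and the values $F^{(k)}(a)$, $0\le k\le r$, of all pairs $(F,a)$. Let $V$ be spanned by the valuations $v(a)$ of the pairs $(\log,a)$. Then $(K,V)$ is a logarithmic pair, and $K\neq\R$.

For the pairs $(\log,a)$, the conditions \eqref{eq:respect} reduce to $D\log a=Da/a$. It is enough to impose them at points whose valuations form a basis of $V$. Indeed, the other points are products of rational powers of these and of an element of valuation $0$.

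Divide the frozen pairs into $s$ groups according to the $\approx_1$-class of their points, and let $p_i$ be the size of the $i$th group. Each frozen pair imposes $r+1$ linear conditions on $D|_K$. If the configuration is rigid, a derivation satisfying all these conditions vanishes on $X$, hence on $K$ by \eqref{eq:respect}. Therefore
\begin{equation}\label{eq:upper}
\rk K\le\dim V+\sum_{i=1}^s(r+1)p_i .
\end{equation}

The pairs of the $i$th group have a common slow germ $F_i$, and their points are at finite distance from one of them, say $a_i$. Put $d_i+1=(r+1)p_i$, and list these points, each $r+1$ times, as $x_0,\dots,x_{d_i}$. The divided differences $F_i[x_0,\dots,x_k]$ are rational in the points and in the derivatives of $F_i$ of order at most $r$ at these points. So they belong to $K$. By the mean value theorem for divided differences and Lemma~\ref{lem:reg}(3),
\[
k!\,F_i[x_0,\dots,x_k]=F_i^{(k)}\big(a_i+O(1)\big)=F_i^{(k)}(a_i)+O(a_i^{-k-1}).
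\]
Proposition~\ref{prop:rank} now contradicts \eqref{eq:upper}.
\end{proof}

\subsection{O-minimality of germs adapted to an atlas: Theorem A}

\begin{defn}
Fix an atlas and $a\in\Omega$. A smooth germ is \emph{elementary at $a$} if, on some open set $U\subseteq\R$ with $a\in U^*$, it is a rational function with nonvanishing denominator of $x$ and finitely many $\Lambda_a^{(k)}$, $k\ge0$.

A germ $f$ is \emph{adapted} to the atlas if, for every $a\in\Omega$, one of the following holds:
\begin{enumerate}
\item $f$ is elementary at $a$;
\item $f=\Psi^{-1}\circ\Phi$, where $\Phi\in\D$ is elementary at $a$ and $\Psi\in\D$ is elementary at $f(a)$.
\end{enumerate}
\end{defn}

\begin{thmA}
Let $\mathcal F$ be a family of analytic germs, all adapted to the same atlas. Then $\Rae(\mathcal F)$ is o-minimal.
\end{thmA}

\begin{proof}
A \emph{term} is a composition of functions of the following two kinds: analytic functions $\R^n\to\R$ definable in $\Ran$, and the functions $t\mapsto f^{(k)}(c_f+t^2)$, where $f\in\mathcal F\cup\{\log\}$, $k\ge0$ and $c_{\log}=1$. Terms are analytic, and their partial derivatives are terms. The expansion of the real field by all terms has the same definable sets as $\Rae(\mathcal F)$. To recover a restricted analytic function, compose it in each variable with $2t/(1+t^2)$.

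We verify the hypothesis of (F2). Steps 2 and 3 are a version of Lion's theorem \cite{Lio}, included for completeness.

\smallskip
\emph{1. A system of $n$ terms in $n$ variables has finitely many nonsingular zeros.} Otherwise it has a nonsingular zero $z\in(\R^*)^n\setminus\R^n$. List the variables and all the subterms of the system. Whenever $f^{(k)}(c_f+t^2)$ occurs, add $c_f+t^2$ and $f(c_f+t^2)$ to the list. Let $X$ be the set of values of the listed terms at $z$, and let $D$ be given by Proposition~\ref{prop:der} for a large order.

Then $D$ respects each $f$ that occurs at the corresponding point $a=c_f+t(z)^2$, to the order needed. For finite $a$, this holds because $f$ is $\Ran$-definable near $a$. For infinite $a$, it follows from adaptedness and the chain rule, since $a$ and $f(a)$ belong to $X$. By induction,
\[
D(t(z))=\sum_i\partial_it(z)\,Dz_i
\]
for every listed term $t$. As $z$ is a nonsingular zero, all the $Dz_i$ vanish. So $D$ vanishes on $X$, a contradiction.

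\smallskip
\emph{2. If the system depends on $p$ parameters, the number of nonsingular zeros is bounded.} We use induction on $p$. The statement for $p$ parameters has the following consequence.

\smallskip
$(*)$ \emph{Let $\Phi(y,t)$ be a system of terms, with $t\in\R^p$. For almost every $t$ such that $0$ is a regular value of $\Phi(\cdot,t)$, the number of components of $M_t=\{\Phi(\cdot,t)=0\}$ is at most a constant independent of $t$.}
\smallskip

Indeed, by the theorems of Sard and Fubini, there is a point $c$ such that $|y-c|^2$ is a Morse function on $M_t$ for almost all these $t$. It has a minimum on each component. Its critical points give nonsingular zeros $(y,\lambda)$ of the square system $\Phi=0$, $y-c=\sum_j\lambda_j\nabla_y\Phi_j$, which has $p$ parameters.

Now let $P(x,s,t)$ be a square system in $x$, with parameters $(s,t)\in\R\times\R^p$. Apply $(*)$ to the curves
\[
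M_t=\{(x,s,w):P=0,\ w\det\partial_xP=1\}.
\]
The function $s$ has no critical point on $M_t$, so it is injective on each component. This bounds the number of nonsingular zeros for all $s$ and almost all $t$. Nonsingular zeros persist under perturbation, so the bound holds for all $t$.

\smallskip
\emph{3. For a term $P(x,b)$, the number of components of $Z_b=\{P(\cdot,b)=0\}$ is bounded.} Apply $(*)$ and Sard's theorem to the equation $P^2+\varepsilon|x|^2+u^2=\eta$ in $(x,u)$, and project. There is $N$ such that
\[
C(b,\varepsilon,\eta)=\{x:P(x,b)^2+\varepsilon|x|^2\le\eta\}
\]
has at most $N$ components for almost all $(b,\varepsilon,\eta)$.

Fix $b$ and $R>0$, and let $Z=Z_b\cap\{|x|\le R\}$. Choose such parameters with $\varepsilon_j\downarrow0$, with $\eta_j/\varepsilon_j$ decreasing strictly to $R^2$, and with $b_j\to b$ so fast that $Z\subseteq C(b_j,\varepsilon_j,\eta_j)$. These compact sets converge to $Z$ in the Hausdorff metric, so $Z$ has at most $N$ components. Letting $R\to+\infty$, the same holds for $Z_b$.

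\smallskip
Finally, a quantifier-free definable set is a projection of the zero set of a term. The coefficients of an affine subspace can be included among the parameters $b$. Hence (F2) applies.
\end{proof}

\section{Linearization of the exponential}\label{sec:B}

\subsection{Oscillation of definable equations}

A potential $P$ is \emph{oscillatory} if the solutions of $y''+Py=0$ have arbitrarily large zeros. Let $Z_P(x)$ be the number of zeros of a nonzero solution in $[x_0,x]$. By Sturm's separation theorem it is well defined up to $O(1)$, and $Z_{g^*P}=Z_P\circ g+O(1)$.

The next lemma shows that two definable equations which oscillate at different rates produce a definable coordinate measuring the oscillation.

\begin{lem}\label{lem:osc}
Let $P_1,P_2$ be oscillatory germs definable in an o-minimal structure, with $Z_{P_2}-Z_{P_1}\to+\infty$. Then its Pfaffian closure defines germs $w\to+\infty$ and $P\to1$ such that $P_2=w^*P$.
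\end{lem}

\begin{proof}
The germ $P_2-P_1$ has a constant sign, which is positive by Sturm's comparison theorem. Let $u$ be an antiderivative of $(P_2-P_1)^{1/2}$, and let $u_\infty\le+\infty$ be its limit. Write $P_1=u^*p$. Then $p$ is a definable germ to the left of $u_\infty$, and $P_2=u^*(p+1)$.

Suppose that $u_\infty<+\infty$. The zeros of the solutions of $y''+py=0$ accumulate at $u_\infty$, so $p$ eventually increases to $+\infty$. The quantity $y^2+y'^2/p$ is then nonincreasing, and all solutions are bounded. Take two solutions with Wronskian $1$, and write $y_1+iy_2=\rho e^{i\phi}$. Then $\rho$ is bounded and $\phi'=\rho^{-2}$.

By variation of constants, a nonzero solution of $y''+(p+1)y=0$ has the form
\[
y=|c|\,\rho\cos(\phi-\arg c),\qquad c'=-iy\rho e^{i\phi},
\]
with $c$ complex valued and nowhere zero. Thus $|c'/c|\le\rho^2$, and $\arg c$ is bounded because the interval is finite. At the zeros of $y$ we have $c'=0$, so $\phi-\arg c$ has a positive derivative there. Therefore both $y$ and $y_1$ have $\phi/\pi+O(1)$ zeros up to a given point. This contradicts the hypothesis.

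So $u_\infty=+\infty$. Since $p$ is oscillatory, its limit belongs to $[0,+\infty]$. The definable germ $z=(p+1)^{-1/4}$ is therefore bounded, and $z''\to0$. Let $w_1$ be an antiderivative of $z^{-2}$, so that $w_1\to+\infty$. By \eqref{eq:liouville}, $p+1=w_1^*P$ with $P\circ w_1=1+z^3z''\to1$. We take $w=w_1\circ u$.
\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}[Proof of Theorem B]
(1) Let $\theta\in\R/\Z$. Near $\theta$, a suitable ratio of two solutions of the Hill equation has a positive derivative and Schwarzian derivative $2q$. Restrict it to a small interval, and extend it to a smooth increasing diffeomorphism $\chi_\theta$ of $\R$ with $\chi_\theta(t+1)=\chi_\theta(t)+1$. Then $q=\frac12S\chi_\theta$ on a periodic open neighborhood $U_\theta$ of $\theta+\Z$. The germ $A_\theta=\chi_\theta\circ A$ is an Abel function of $\exp$, and
\[
Q=\tfrac12SA_\theta\qquad\text{on }A^{-1}(U_\theta).
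\]

For $a\in\Omega$, let $\theta(a)\in\R/\Z$ be the standard part of $A(a)$ modulo $\Z^*$. Since $A\circ\log=A-1$ and $A'\to0$, the relation $a\approx_1b$ implies $\theta(a)=\theta(b)$. So $\Lambda_a=A_{\theta(a)}$ is an atlas of type (I), and $Q$ is elementary at every point. Theorem A applies.

\smallskip
(2) Let $q$ be resonant. By Sturm's theorems and periodicity, the distances between consecutive zeros of the nonzero solutions of the Hill equation are bounded above and below by positive constants. Hence $Q$ is oscillatory, and the number of zeros in $[x,e^x]$ of a nonzero solution of $y''+Qy=0$ is bounded.

Suppose that $Q$ is definable in an o-minimal structure which is not exponentially bounded. Inverting a germ which exceeds every $\exp_n$, we get a definable germ $g\to+\infty$ with $g\le\log_n$ for all $n$. Then $A-A\circ g\to+\infty$, so $Z_Q-Z_{g^*Q}\to+\infty$. By Lemma~\ref{lem:osc}, the Pfaffian closure defines $w$ and $P\to1$ with $Q=w^*P$.

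Let $f=w\circ\exp\circ w^{-1}$. This germ is definable, and $f^*P=P$. For a nonzero solution of $y''+Py=0$, the distance between consecutive zeros tends to $\pi$, while the number of zeros in $[t,f(t)]$ is bounded. So $f-\id$ is bounded. By o-minimality, $f'\to1$ and $f''\to0$.

The energy $E=y'^2+Py^2$ of such a solution satisfies $|E'|\le E\,|P'|/P$. Since $P$ is eventually monotone, $E$ has a finite positive limit $E_\infty(y)$. Thus $E_\infty$ is a positive definite quadratic form on the space of solutions. As $f'\to1$ and $f''\to0$, it is invariant under the operator
\[
y\longmapsto(y\circ f)\,f'^{-1/2}.
\]
This operator is conjugate to the monodromy $y(t)\mapsto y(t+1)$ of the Hill equation. So all integer powers of the monodromy are uniformly bounded, and all solutions of the Hill equation are bounded on $\R$. This contradicts resonance.

\smallskip
(3) Let $q$ be non-resonant. We first find a quadratic form $\omega$ in the solutions which is positive and $1$-periodic. The monodromy has determinant $1$.

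If all solutions are bounded, the monodromy is a rotation in some basis $y_1,y_2$, and we take $\omega=y_1^2+y_2^2$. Otherwise its eigenvalues are real, and some nonzero solution has finitely many zeros. By Sturm's theorem, all nonzero solutions do. An eigenvector has a periodic zero set, hence no zero, so its eigenvalue is positive. Thus there are either two positive eigenvectors $y_1,y_2$ with reciprocal eigenvalues, or a positive periodic solution $y_1$. We take $\omega=y_1y_2$ or $\omega=y_1^2$.

Scale $\omega$ so that $\int_0^1dt/\omega=1$, and let $\chi'=1/\omega$. For $z=\omega^{1/2}$, the function $z^3(z''+qz)$ is a constant $\kappa$, namely the determinant of $\omega$ in a basis with Wronskian $1$ \cite{Pin}. By \eqref{eq:liouville}, $q=\chi^*\kappa$. (This reduction is classical, see \cite{LP}.) So $A_1=\chi\circ A$ is an analytic Abel function of $\exp$, and $Q=A_1^*\kappa$ is definable in $\Rae(A_1)$. This structure is o-minimal by Theorem A, applied to the constant atlas $\Lambda_a=A_1$. It is not exponentially bounded, because $A_1$ is slow.
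\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
We may replace $\mathcal S$ by its Pfaffian closure. Part (1) is Theorem B(2). It implies that no definable germ $u\to+\infty$ satisfies $u=O(A)$.

(2) Let $g\to+\infty$ be definable and commute with $\exp$. Then $\exp^*g^*Q=g^*Q$, so $\eta=g^*Q-Q$ satisfies $e^{2x}\eta(e^x)=\eta(x)$. If $\eta\ne0$, let $u$ be an antiderivative of $|\eta|^{1/2}$. Then $u\circ\exp-u$ is a positive constant, so $u\to+\infty$ and $u=O(A)$, which is excluded. Hence $g^*Q=Q$.

The operator $y\mapsto(y\circ g)\,g'^{-1/2}$ therefore acts on the solutions of $y''+Qy=0$, and it commutes with the operator induced by $\exp$. The latter has the distinct eigenvalues $-e^{\pm1/2}$. So the solution coming from Example~\ref{ex:q} is preserved up to a factor. Its zeros are the points $x_m=A^{-1}(m)$. It follows that, for some $n\in\Z$, we have $g(x_m)=x_{m+n}$ for all large $m$. Thus $g$ agrees with the $n$th iterate of $\exp$ at arbitrarily large points, hence as a germ.

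(3) Let $z$ be a definable solution, and let $u'=z^{-2}$. By \eqref{eq:liouville}, $Q=u^*1$, so $u=\pi Z_Q+O(1)$. Hence $u\to+\infty$ and $u=O(A)$, which is excluded.
\end{proof}

\section{Groups of germs and hyperbolic germs}\label{sec:C}

\subsection{Proof of Theorem C}

\begin{proof}[Proof of Theorem C]
If (2) holds, the set of fixed points of each $L^{-1}\circ\gamma\circ L$ is bounded above or contains a half-line. This gives (1).

Assume (1). Since $G$ is countable, there is a continuous strictly increasing germ $B\ge x^2$ which bounds all the germs
\[
\gamma,\qquad\gamma',\qquad|\gamma^{(j)}/\gamma'|,\qquad1/|\gamma-\id|\qquad\qquad(\gamma\in G\setminus\{\id\},\ j\ge1).
\]
Let $B_k$ be its $k$th iterate, and fix a tower $(L_n)$. Some germ tending to $+\infty$ lies below all of the countably many germs $B_k^{-1}\circ L_n$. By Lemma~\ref{lem:limit}(3), there is an analytic limit $L$ such that
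\begin{equation}\label{eq:BL}
B_k\circ L\le L_n\qquad\text{for all }k,n .
\end{equation}

\emph{1. For every $\gamma\in G$, the germ $\gamma\circ L$ is a limit.} Let $F=L\circ L_n^{-1}$. By \eqref{eq:BL}, $B\circ F\le L_{n+1}\circ L_n^{-1}\le\log x$. By Lemma~\ref{lem:reg}(3), $xF'=o(1/\log x)$. So $\gamma\circ F$ is regular by \eqref{eq:faa}.

\smallskip
\emph{2. A free action.} For $t,t'\in\Omega$, write $t\equiv t'$ if $|t-t'|\le1/B_k(t)$ for all $k$. This is an equivalence relation, since $B(t)\ge t+1$ and $B_{k+1}\ge B_k^2$. It is $G$-invariant: if $t\equiv t'$, the mean value theorem gives
\[
|\gamma(t)-\gamma(t')|\le\frac{B_2(t)}{B_{k+3}(t)}\le\frac1{B_{k+1}(t)}\le\frac1{B_k(\gamma(t))}.
\]
For $\gamma\ne\id$ we have $|\gamma(t)-t|\ge1/B(t)>1/B_2(t)$. So $G$ acts freely on $\Omega/{\equiv}$.

If $a\approx_\infty b$, then $L_n(a)-L_n(b)$ is finite for some $n$. Since $L\circ L_n^{-1}$ is slow, $|L(a)-L(b)|\le1/L_n(a)$. By \eqref{eq:BL}, it follows that $L(a)\equiv L(b)$.

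\smallskip
\emph{3. The atlas.} Choose one $\equiv$-class in each $G$-orbit. For $a\in\Omega$, let $\gamma_a$ be the unique element of $G$ which sends the class of $L(a)$ to a chosen class. By Steps 1 and 2,
\[
\Lambda_a=\gamma_a\circ L
\]
is an atlas of type (II).

Let $h=L^{-1}\circ\gamma\circ L$ with $\gamma\in G$, and let $b=h(a)$. Then $L(b)=\gamma(L(a))$, so $\gamma_b\circ\gamma=\gamma_a$. This means that $h=\Lambda_b^{-1}\circ\Lambda_a$. Hence every element of $L^{-1}GL$ is an analytic germ adapted to the atlas, and Theorem A gives (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hyp}}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
Let $L$ be a limit of a tower, and put $\varphi_0=x+L/x$. Let $\chi$ be a smooth increasing diffeomorphism of $\R$ which commutes with $t+1$ and has infinitely many isolated fixed points in $[0,1]$.

By (F4), there is $\Psi\in\D^\omega$ such that $\Psi-\chi^{-1}\circ\varphi_0$ and all its derivatives are $O(e^{-2x})$. Put $\varphi=\chi\circ\Psi$. The derivatives of positive order of $\chi$ and $\chi^{-1}\circ\varphi_0$ are bounded, so $\varphi-\varphi_0$ and all its derivatives are $O(e^{-2x})$ as well. By Lemma~\ref{lem:limit}(2), $\varphi=x+\Lambda/x$, where $\Lambda$ is a limit of the tower. Define
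\[
f=\Psi^{-1}\circ(\Psi+1)=\varphi^{-1}\circ(\varphi+1).
\]
The first expression shows that $f$ is analytic. The second shows that $f$ is adapted to the constant atlas $\Lambda_a=\Lambda$. By Theorem A, $\Rae(f)$ is o-minimal. Since $\varphi'=1+O(x^{-3/2})$, we have $f=x+1+O(x^{-3/2})$. Since $\varphi-\id\to0$, the germ $\varphi$ is the limit of the Koenigs sequence $(f^{\circ n}-n)_n$.

Suppose that a solution $\psi$ of $\psi\circ f=\psi+1$ is definable in an o-minimal expansion of $\Ran$. Then $\psi-\id$ has a limit in $[-\infty,+\infty]$, and so does $\psi-\varphi$. As $\psi-\varphi$ is $f$-invariant, it is constant. So $\varphi$ is definable on a half-line. For a large integer $m$, the restriction of $\Psi^{-1}$ to $[m,m+1]$ is definable in $\Ran$. Hence $\chi=\varphi\circ\Psi^{-1}$ is definable on $[m,m+1]$. It has infinitely many isolated fixed points there, which contradicts o-minimality.
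\end{proof}

\begin{thebibliography}{MRRZ}

\bibitem[Arn]{Arn} V.~I. Arnold, \emph{Small denominators I. Mapping the circle onto itself}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{25} (1961), 21--86.

\bibitem[ADH]{ADH} M.~Aschenbrenner, L.~van den Dries and J.~van der Hoeven, \emph{Revisiting second-order linear differential equations over Hardy fields}, arXiv:2603.02013.

\bibitem[Bos]{Bos} M.~Boshernitzan, \emph{Hardy fields and existence of transexponential functions}, Aequationes Math. \textbf{30} (1986), 258--280.

\bibitem[vdD]{vdD} L.~van den Dries, \emph{$T$-convexity and tame extensions II}, J. Symbolic Logic \textbf{62} (1997), 14--34.

\bibitem[DHK]{DHK} L.~van den Dries, J.~van der Hoeven and E.~Kaplan, \emph{Logarithmic hyperseries}, Trans. Amer. Math. Soc. \textbf{372} (2019), 5199--5241.

\bibitem[DM]{DM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

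\bibitem[Eca]{Eca} J.~\'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, Paris, 1992.

\bibitem[Fu]{Fu} Y.~Fu, \emph{Towards trans-exponential o-minimal expansion of $(\R,+,\cdot,0,1,<)$}, arXiv:2604.03477.

\bibitem[GY]{GY} A.~Grigoriev and S.~Yakovenko, \emph{Topology of generic multijet preimages and blow-up via Newton interpolation}, J. Differential Equations \textbf{150} (1998), 349--362.

\bibitem[JW]{JW} G.~O. Jones and A.~J. Wilkie, \emph{Locally polynomially bounded structures}, Bull. Lond. Math. Soc. \textbf{40} (2008), 239--248.

\bibitem[KRS]{KRS} T.~Kaiser, J.-P. Rolin and P.~Speissegger, \emph{Transition maps at non-resonant hyperbolic singularities are o-minimal}, J. Reine Angew. Math. \textbf{636} (2009), 1--45.

\bibitem[Kne]{Kne} H.~Kneser, \emph{Reelle analytische L\"osungen der Gleichung $\varphi(\varphi(x))=e^x$ und verwandter Funktionalgleichungen}, J. Reine Angew. Math. \textbf{187} (1949), 56--67.

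\bibitem[Koe]{Koe} G.~Koenigs, \emph{Recherches sur les int\'egrales de certaines \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{1} (1884), suppl\'ement, 3--41.

\bibitem[LP]{LP} V.~F. Lazutkin and T.~F. Pankratova, \emph{Normal forms and versal deformations for Hill's equation}, Funct. Anal. Appl. \textbf{9} (1975), 306--311.

\bibitem[Lio]{Lio} J.-M. Lion, \emph{Finitude simple et structures o-minimales}, J. Symbolic Logic \textbf{67} (2002), 1616--1622.

\bibitem[LMS]{LMS} J.-M. Lion, C.~Miller and P.~Speissegger, \emph{Differential equations over polynomially bounded o-minimal structures}, Proc. Amer. Math. Soc. \textbf{131} (2003), 175--183.

\bibitem[MRRZ]{MRRZ} P.~Marde\v si\'c, M.~Resman, J.-P. Rolin and V.~\v Zupanovi\'c, \emph{The Fatou coordinate for parabolic Dulac germs}, J. Differential Equations \textbf{266} (2019), 3479--3513.

\bibitem[MM]{MM} D.~Marker and C.~Miller, \emph{Levelled o-minimal structures}, Rev. Mat. Univ. Complut. Madrid \textbf{10} (1997), 241--249.

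\bibitem[Pad]{Pad} A.~Padgett, \emph{Sublogarithmic-transexponential series}, arXiv:2211.06736.

\bibitem[PRRS]{PRRS} D.~Peran, M.~Resman, J.-P. Rolin and T.~Servi, \emph{Linearization of complex hyperbolic Dulac germs}, arXiv:2109.00284.

\bibitem[Pin]{Pin} E.~Pinney, \emph{The nonlinear differential equation $y''+p(x)y+cy^{-3}=0$}, Proc. Amer. Math. Soc. \textbf{1} (1950), 681.

\bibitem[RSW]{RSW} J.-P. Rolin, P.~Speissegger and A.~J. Wilkie, \emph{Quasianalytic Denjoy--Carleman classes and o-minimality}, J. Amer. Math. Soc. \textbf{16} (2003), 751--777.

\bibitem[Spe]{Spe} P.~Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. \textbf{508} (1999), 189--211.

\bibitem[Sze]{Sze} G.~Szekeres, \emph{Fractional iteration of exponentially growing functions}, J. Austral. Math. Soc. \textbf{2} (1961/62), 301--320.

\bibitem[Whi]{Whi} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

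\bibitem[Wil96]{Wil96} A.~J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\bibitem[Wil99]{Wil99} A.~J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. (N.S.) \textbf{5} (1999), 397--421.

\end{thebibliography}

\end{document}
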